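# Estimating Matching and Vertex Cover Size in One Pass with $o(n)$ Bits

Claude

*Autonomous unpublished manuscript*

**Abstract.** The greedy algorithm estimates the maximum matching size and the minimum vertex cover size of an $n$-node graph within a factor of 2, using one pass over the edges and one bit per node. For general graphs in adversarial order, no constant factor was known to be achievable with $o(n)$ bits. We give `RefMatch`, a one-pass algorithm that estimates both quantities within a factor of $2+\epsilon$ using $O(n(\log\log n)^3/\log n)$ bits. For vertex cover the factor is optimal, since a $(2-\epsilon)$-approximation needs $\Omega(n)$ bits. We also obtain an $\alpha$-approximation in $O(n(\log\log n)^3/(\alpha^2\log n))$ bits for $3\le\alpha\le n^{1/5}$. The algorithm builds on the reference set technique that Liu, Villalobos and Zhang developed for correlation clustering.

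## 1 Introduction

In the matching size problem, the input is an undirected graph $G$ on $n$ nodes, and the task is to approximate $\mu(G)$, the largest number of pairwise disjoint edges. The vertex cover size problem asks instead for $\tau(G)$, the smallest number of nodes that touch every edge. The two quantities satisfy $\mu(G)\le\tau(G)\le2\mu(G)$.

Matching size is among the most studied estimation problems in graph streams. Constant-factor algorithms with sublinear space are known for graphs of bounded arboricity [9, 12, 24]. They are also known when the edges are independent random samples or arrive in random order [13, 20], following the polylogarithmic approximation of [18].

**Edge-Arrival Streams.** We assume nothing about the graph or the order. The node set is $V=[n]$. An adversary fixes a sequence of edges, possibly with repetitions, and the algorithm reads it once. Space is measured in bits and includes all random bits that the algorithm retains.

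A greedy maximal matching gives a 2-approximation of both $\mu$ and $\tau$. Computing its size takes $n+O(\log n)$ bits: a counter, and a flag for each node that records whether it is matched. To our knowledge, no asymptotically smaller bound was known for any constant factor. The space needed to estimate matching size has been raised as an open problem in several papers [4, 12, 18]. We answer its most basic form:

> *Can the maximum matching size of an arbitrary graph be approximated within a constant factor in one adversarial-order pass with $o(n)$ bits?*

**Motivations.** There are two reasons to focus on the threshold of $n$ bits.

*Less than one bit per node.* Greedy decides the fate of an edge from the states of its endpoints. An algorithm with $o(n)$ bits cannot store these states, so it needs a different way to account for most of the edges.

*Approximation thresholds.* For Max-Cut, the best factor achievable with $o(n)$ bits is exactly 2 [19]. For matching and vertex cover, the corresponding factor was not known to be finite.

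**Our Contribution.** A number $Y$ is an *$\alpha$-approximation* of $X$ if $X\le Y\le\alpha X$. We call $Y$ an *$\alpha$-estimate* for $G$ if
$$\tau(G)\le Y\le\alpha\,\mu(G).$$
An $\alpha$-estimate is an $\alpha$-approximation of $\mu(G)$ and of $\tau(G)$ simultaneously. Logarithms are base 2, and asymptotic notation hides dependence on the constant $\epsilon$.

1. We answer the question affirmatively, with essentially the approximation factor of greedy.
   - For every constant $\epsilon>0$, `RefMatch` computes a $(2+\epsilon)$-estimate with probability $0.99$ in one pass and $O(n(\log\log n)^3/\log n)$ bits (Theorem 2.8).
   - For $3\le\alpha\le n^{1/5}$, an $\alpha$-estimate can be computed in one pass and $O(n(\log\log n)^3/(\alpha^2\log n))$ bits (Theorem 2.10).

2. We determine the threshold for vertex cover.
   - A one-pass $(2-\epsilon)$-approximation of $\tau$ needs $\Omega(n)$ bits (Theorem 3.1). This is a short consequence of a theorem of Kapralov and Krachun [19]. With our algorithm, it shows that the infimum of the factors achievable for $\tau$ in $o(n)$ bits is exactly 2.

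The saving over greedy is nearly a logarithmic factor. We do not prove that this saving is the largest possible, or that the factor 2 is optimal for $\mu$.

**A Comparison with Assadi, Khanna and Li [4].** The best previous tradeoff for general graphs is the $\tilde O(n/\alpha^2)$-space $\alpha$-approximation of [4]. That bound is sublinear only if $\alpha$ grows with $n$, whereas ours is sublinear already at $\alpha=2+\epsilon$. The same paper proves that $\Omega(n/\alpha^2)$ bits are necessary when edges can also be deleted. Our bound is $o(n/\alpha^2)$, so that lower bound does not extend to insertion-only streams.

**Other Related Work.** Our starting point is the algorithm of Liu, Villalobos and Zhang [23] for correlation clustering cost in node-arrival streams. They store a random *reference set* and run a greedy process on it. This splits the nodes into a set $A$, whose outcome the reference set determines, and a low-degree remainder $B$. The two parts are then estimated separately. We follow this plan. However, they explore $B$ using additional passes, which we do not have, so we need a different estimator for $B$.

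That a greedy algorithm run on a sample leaves a sparse remainder is a familiar principle [2, 22]. Matchings in node-sampled subgraphs are central to parallel algorithms [7, 10, 14]. The closest of these to our analysis is [7], which studies greedy matching in a random edge order. Our order is adversarial.

Our estimator for $B$ rests on classical results about the matching polynomial [15, 16]. Abért, Csikvári, Frenkel and Kun [1] used them to estimate matching parameters from local statistics. A square-root dependence on the degree also appears in the correlation decay bound of [6]. Using Chebyshev polynomials to estimate from a sublinear sample is an idea of Wu and Yang [26], who applied it to the support size problem of [25]. Reweighting subgraph counts under node sampling is standard [17, 21].

For *finding* a matching in one pass and $\tilde O(n)$ space, Assadi, Jiang and Xiang [3] recently proved that the factor 2 is optimal. For constraint satisfaction problems, a different combination of high-degree and low-degree sampling gives one-pass sublinear algorithms [5].

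## 2 The Algorithm

**Greedy and Random Matchings.** The greedy algorithm adds an arriving edge to its matching $M$ if both endpoints are free. The matched nodes form a vertex cover, so $2|M|$ is a 2-estimate. We will also use a smooth substitute for a maximal matching. Fix $\epsilon\in(0,1]$ and let $q=\lceil20/\epsilon\rceil$.

**Definition 2.1 (monomer-dimer value).** The *monomer-dimer distribution* of a graph $H$ gives each matching $M$ of $H$ probability proportional to $q^{|M|}$. We write $\Phi(H)$ for the expectation of $|M|$ under this distribution.

Table 1 lists our parameters. We write $\mu,\tau$ for $\mu(G),\tau(G)$. We may assume that $n$ is sufficiently large in terms of $q$, since otherwise we can run greedy. In particular,
$$k\ge1,\qquad \Lambda\ge32,\qquad 2\le D\le\Lambda^2,\qquad p\le q^{-3},\qquad p=\Theta\!\left(\frac{(\log\log n)^2}{\log n}\right).$$

*Table 1: Notation and parameters.*

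| Notation | Meaning |
|---|---|
| $G_t$ | simple graph formed by the first $t$ stream items |
| $N_t(v)$ | neighbors of $v$ in $G_t$ |
| $\Lambda=\lceil\log n\rceil$ | length of a node name |
| $k=\lfloor\log n/(60\log\Lambda)\rfloor$ | degree of the approximating polynomial |
| $D=\lfloor k^2/(q\log^2(2q))\rfloor$ | degree bound for $G[B]$ |
| $p=5q\Lambda/D$ | sampling rate of the reference set $R$ |
| $\rho=\Lambda^{-4}$ | sampling rate of the test set $S$ |

**High-Level Ideas of `RefMatch`.** We can afford to run greedy on a random reference set $R$ of density $p$. While it runs, we can ask of any node outside $R$ whether it *would* have been matched had it belonged to $R$. Following one such node costs one bit and does not disturb the process on $R$. Roughly, $A$ is the set of nodes for which the answer is yes, and $B=V\setminus A$.

A node has no influence on greedy until it is matched. This has two consequences. First, the probabilities of belonging to $A$ are essentially the loads of a fractional matching, so $A$ is not too large. Second, if many pairwise non-adjacent neighbors of $v$ stay free, then one of them is likely to be in $R$, and it would have matched $v$.

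We want the second fact to imply that $G[B]$ has maximum degree $O(\log n/p)$. A neighborhood in $G$ may be a clique, however. We therefore run the process on $q$ copies of the nodes, connected so that each neighborhood is a union of fewer than $q$ independent sets.

It remains to account for $G[B]$. We cannot explore this graph, because we only know which nodes are in $B$ among those followed from the start. We can, however, store $G[B\cap S]$ for a sparse random set $S$. This lets us count connected patterns with up to $k=\Theta(\log n/\log\log n)$ edges. We show that in a graph of maximum degree $D$, patterns with $O(\sqrt D)$ edges determine $\Phi$ up to a small relative error.

The square root is what makes the space sublinear. It allows $D$ to be nearly $\log^2n$, and hence $p$ to be nearly $1/\log n$.

**Node Partition Using $R$.** The elements of $V\times[q]$ are called *copies*. An edge $uv$ gives rise to the *lifted edges* $\{(u,i),(v,j)\}$ for $i\ne j$. The reference set $R$ contains each copy independently with probability $p$. All copies start unmarked, and Algorithm 1 is applied to each stream item. For now we let the process run on all copies and ignore space.

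> **Algorithm 1: `Mark`$(uv)$**
>
> For each $(i,j)\in[q]^2$ with $i\neq j$, in lexicographic order:
> 1. Let $a=(u,i)$ and $b=(v,j)$. If either is marked, skip this pair.
> 2. If $b\in R$, mark $a$. If $a\in R$, mark $b$.

Let $M_R$ be the set of lifted edges that mark both of their endpoints. This is the greedy matching on $R$, and a copy in $R$ is marked exactly when $M_R$ matches it.

Let $U_t=U_t(R)$ be the set of copies that are unmarked after $t$ stream items. A repeated edge changes no mark. Indeed, if both ends of a lifted edge remain unmarked after it is processed once, then neither is in $R$.

**Definition 2.2 (the partition $A,B$).** Each node $v$ draws an independent uniform index $\chi(v)\in[q]$. Let $B_t$ be the set of nodes $v$ such that $U_t$ contains $(v,\chi(v))$ and at least one other copy of $v$. Let $B$ be this set at the end of the stream, and let $A=V\setminus B$.

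The sets $B_t$ can only shrink over time. Our first lemma formalizes the statement that unmarked copies have no influence.

**Lemma 2.3.** Fix $t$, a set $Y$ of copies that spans no lifted edge, and a subset $X\subseteq Y$. The event $U_t\cap Y=X$ is independent of $R\cap X$.

*Proof.* Suppose that $U_t(R)\cap Y=X$ and that $R'$ agrees with $R$ outside $X$. It suffices to show $U_t(R')\cap Y=X$, because then the event is determined by $R\setminus X$.

We prove by induction over the lifted edges, up to time $t$, that the runs with $R$ and $R'$ have the same marks on $R\cup Y$. Consider a lifted edge $\{a,b\}$ with $a\in R\cup Y$. It newly marks $a$ exactly when $a$ is unmarked and $b$ is an unmarked member of the reference set. There are two cases.

1. *$b\notin X$.* Then $b$ is in both reference sets or in neither. If it is in both, it has the same mark in both runs by induction. The outcome for $a$ is therefore the same.
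2. *$b\in X$.* Since $Y$ spans no lifted edge, $a\notin Y$, and so $a\in R$. In the run with $R$, the copy $b$ stays unmarked through time $t$. Thus $a$ is already marked in that run, since otherwise this edge would mark $b$. By induction, $a$ is already marked in both runs. ∎

Taking $X=Y=\{a\}$ shows that whether a copy is marked is independent of whether it belongs to $R$:
$$\Pr[a\in R\text{ and }a\text{ is marked at the end}]=p\cdot\Pr[a\text{ is marked at the end}].\tag{1}$$
Larger sets $Y$ give the degree bound.

**Lemma 2.4.** With probability at least $1-q/n^2$, the graph $G_t[B_t]$ has maximum degree at most $D$ for every $t$.

*Proof.* Fix $v\in V$, $j\in[q]$ and $t$. The set $Y=N_t(v)\times\{j\}$ spans no lifted edge. Call the triple $(v,j,t)$ *bad* if $U_t\cap Y$ has more than $D/q$ elements and is disjoint from $R$. By Lemma 2.3,
$$\Pr[(v,j,t)\text{ is bad}]=\sum_{X\subseteq Y,\ |X|>D/q}\Pr[U_t\cap Y=X]\,(1-p)^{|X|}\le e^{-pD/q}\le n^{-5}.$$
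The pair $(G_t,U_t)$ changes only when a new edge arrives, which happens fewer than $n^2$ times. Hence no triple is bad with probability at least $1-q/n^2$.

Assume this, and let $v\in B_t$ and $j\in[q]$. Since $v$ has two unmarked copies, some $(v,i)$ with $i\ne j$ is unmarked. No copy in $U_t\cap(N_t(v)\times\{j\})$ belongs to $R$, because such a copy would have marked $(v,i)$. As $(v,j,t)$ is not bad, at most $D/q$ neighbors $u$ of $v$ have $(u,j)$ unmarked.

Every neighbor of $v$ in $B_t$ has some unmarked copy. Summing over $j$ shows that there are at most $D$ such neighbors. ∎

**Streaming Implementation of the Partition.** The quantity that we estimate is
$$Z=|A|+\Big(2+\frac1q\Big)\Phi(G[B]).$$
It depends on $R$ and $\chi$ only. Algorithm 2 estimates it from an independent test set $S$. The subroutine `Est-Phi` is given in Section 2.2. It runs after the pass and needs $\operatorname{polylog}(n)$ bits beyond its input.

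> **Algorithm 2: `Trial`**
>
> 1. Sample $R$. Put each node in $S$ independently with probability $\rho$, and draw $\chi(v)$ for $v\in S$. Abort as soon as $|R|>2pqn$ or $|S|>2\rho n$.
> 2. Call the copies in $R\cup(S\times[q])$ *tracked*, and keep a mark bit for each. Set $F\gets\emptyset$.
> 3. When the $t$-th item $uv$ arrives:
>    - Run `Mark`$(uv)$, skipping lifted edges with an untracked endpoint.
>    - Delete from $F$ every edge with an endpoint outside $B_t$.
>    - If $u,v\in B_t\cap S$, set $F\gets F\cup\{uv\}$.
>    - Abort if some node has more than $D$ edges in $F$.
> 4. Return $\tilde Z=|A\cap S|/\rho+(2+1/q)\cdot$`Est-Phi`$(B\cap S,F)$.
>
> An aborted trial returns $\infty$.

**Lemma 2.5.** `Trial` uses $O(n(\log\log n)^3/\log n)$ bits and aborts with probability $o(1)$. If it does not abort, it ends with $A\cap S$ and the graph $G[B\cap S]$.

*Proof.* A tracked copy can only be marked through a lifted edge whose other end is in $R$, and that end is tracked. By induction, the stored marks equal those of the full process. They determine $B_t\cap S$. If both endpoints of an edge are in $B_t$, they were also in all earlier sets $B_{t'}$. Hence $F$ is always the edge set of $G_t[B_t\cap S]$. The abort probability is $o(1)$ by Chernoff bounds and Lemma 2.4.

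To store $R$, number the copies from 1 to $qn$, sample them in order, and record the gaps between consecutive members. A gap $g$ takes $O(1+\log g)$ bits in a prefix-free code. There are at most $2pqn$ gaps, and they sum to at most $qn$. By concavity their total length is
$$O(pn\log(1/p))=O(n(\log\log n)^3/\log n).$$
One scan of this list decides whether a copy is in $R$ and locates its mark bit.

The marks take $O(pn)$ bits. The set $S$ with its indices takes $O(\rho n\Lambda)$ bits. The set $F$ takes $O(\rho nD\Lambda)=O(n/\Lambda)$ bits. ∎

**The Main Algorithm.** Algorithm 3 handles small matchings directly. For large matchings it takes the minimum of a constant number of trials.

> **Algorithm 3: `RefMatch`**
>
> 1. In one pass, run the following in parallel:
>    - greedy, storing its matching $M$ as a list and stopping once $|M|>n^{0.9}$;
>    - $5(q+1)$ independent instances of `Trial`, with outputs $\tilde Z_1,\tilde Z_2,\dots$
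> 2. If $|M|\le n^{0.9}$, return $2|M|$. Otherwise return $\min_i\tilde Z_i/(1-2/q)$.

The analysis rests on two lemmas, proved in Sections 2.1 and 2.2. The first relates $Z$ to $\mu$ and $\tau$. The second bounds the error of `Est-Phi`.

**Lemma 2.6.** We always have $Z\ge\tau$. Moreover, $\mathbf E[Z]\le2\cdot\frac{q+1}{q-1}\cdot\mu$.

**Lemma 2.7.** Let $H$ be a fixed graph on a subset of $V$ with maximum degree at most $D$. Let $S$ contain each node independently with probability $\rho$. Given the subgraph $H[S]$ induced by the sampled nodes, `Est-Phi` returns $\tilde\Phi$ such that, with probability at least $1-2n^{-0.1}$,
$$|\tilde\Phi-\Phi(H)|\le\Phi(H)/q+n^{0.8}.$$

**Theorem 2.8 (Main theorem).** For every constant $\epsilon\in(0,1]$ and every edge stream on $n$ nodes, `RefMatch` outputs a number in $[\tau,(2+\epsilon)\mu]$ with probability at least $0.99$. It makes one pass and uses $O(n(\log\log n)^3/\log n)$ bits.

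*Proof.* The space bound follows from Lemma 2.5, since the list $M$ takes $O(n^{0.9}\log n)$ bits. If $|M|\le n^{0.9}$ at the end, then $M$ is maximal and the output is a 2-estimate. So assume that greedy stopped early, in which case $\mu>n^{0.9}$.

Consider one trial, and condition on $R$ and $\chi$ for which the conclusion of Lemma 2.4 holds. This fixes $A$ and $G[B]$, and leaves the distribution of $S$ unchanged. The variable $|A\cap S|/\rho$ has mean $|A|$ and variance at most $n/\rho$. It is therefore within $n^{0.8}$ of $|A|$ with probability $1-o(1)$.

Now apply Lemma 2.7 to $H=G[B]$, together with Lemma 2.5. With probability $1-o(1)$ the trial does not abort and
$$|\tilde Z-Z|\le Z/q+4n^{0.8}\le2Z/q,\tag{2}$$
where the last step uses $Z\ge\tau>n^{0.9}$. By a union bound, (2) holds in all trials with probability $1-o(1)$. The output is then at least $\min_iZ_i\ge\tau$.

By Lemma 2.6 and Markov's inequality, each trial independently satisfies
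$$Z_i\le\frac{q+1}{q}\cdot2\cdot\frac{q+1}{q-1}\cdot\mu$$
with probability at least $1/(q+1)$. Some trial does so with probability at least $1-e^{-5}>0.993$. By (2), the output is then at most
$$2\mu\cdot\frac{q+2}{q-2}\cdot\frac{q+1}{q}\cdot\frac{q+1}{q-1}\le2\mu\,e^{7/(q-2)}\le2\mu\,e^{8/q}\le\Big(2+\frac{20}q\Big)\mu\le(2+\epsilon)\mu.$$
Here we used $q\ge20$ and $e^x\le1+1.25x$ for $0\le x\le0.4$. ∎

### 2.1 Analysis of the Quantity $Z$

For the lower bound on $Z$, we extend $A$ to a vertex cover. For the upper bound, we average two fractional matchings over the randomness of a trial, one from $M_R$ and one from $G[B]$. A node is available to the second only with the probability left unused by the first. Their sum is therefore almost in the matching polytope, and we pay the factor 2 only once.

**Proof of Lemma 2.6.** Let $M_B$ be drawn from the monomer-dimer distribution of $G[B]$.

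*Lower bound.* Fix $R$ and $\chi$, and let $e$ be an edge of $G[B]$. Adding $e$ is a bijection from the matchings that leave both ends of $e$ free to the matchings that contain $e$. It multiplies the weight by $q$. Hence both ends of $e$ are free with probability $\Pr[e\in M_B]/q$, and the expected number of edges with both ends free is $\Phi(G[B])/q$.

Take $A$, the nodes matched by $M_B$, and one endpoint of each edge of $G[B]$ with both ends free. This is a vertex cover of $G$ with expected size at most $Z$. Thus $\tau\le Z$.

*Upper bound.* From now on, probabilities are over $R$, $\chi$ and $M_B$. Let $f_v$ be the number of copies of $v$ that are marked at the end, and let $\ell_v=\mathbf E[f_v]/q$.

Given $R$, the probability that $v\in A$ is $f_v/q$ if $f_v\le q-2$, and is 1 if $f_v\ge q-1$. In both cases it lies between $f_v/q$ and $f_v/(q-1)$. Therefore
$$\ell_v\le\Pr[v\in A]\le\frac q{q-1}\,\ell_v.\tag{3}$$

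For each edge $e$ of $G$, define
$$x_e=\Pr[e\in M_B],\qquad y_e=\frac1{pq}\,\mathbf E[\text{number of lifted edges of }e\text{ in }M_R].$$
A lifted edge in $M_R$ has both ends in $R$, so $y_e\le q^2p^2/(pq)=qp$. By (1),
$$\sum_{e\ni v}y_e=\frac1{pq}\sum_{i\in[q]}\Pr[(v,i)\in R\text{ and }(v,i)\text{ is marked}]=\ell_v.\tag{4}$$
By (3), $\sum_{e\ni v}x_e\le\Pr[v\in B]\le1-\ell_v$. So $x+y$ has total weight at most 1 at every node.

Next let $Q$ be a set of $2s+1$ nodes, where $s\ge1$. We claim that the weight of $x+y$ inside $Q$ is at most $(1+1/q)s$.

- If $2s\ge q$, the node constraints bound this weight by $s+\frac12\le(1+1/q)s$.
- If $2s<q$, then $x$ contributes at most $s$, because it is an average of matchings. The vector $y$ contributes at most $qp\cdot s(2s+1)\le q^2ps\le s/q$.

By Edmonds' theorem (Lemma A.1) applied to $(x+y)/(1+1/q)$,
$$\sum_e(x_e+y_e)\le(1+1/q)\mu.$$
Equations (3) and (4) give $\mathbf E|A|\le\frac{2q}{q-1}\sum_ey_e$. Also, $\mathbf E[\Phi(G[B])]=\sum_ex_e$. Since $2+\frac1q\le\frac{2q}{q-1}$,
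$$\mathbf E[Z]\le\frac{2q}{q-1}\sum_e(x_e+y_e)\le2\cdot\frac{q+1}{q-1}\cdot\mu.\qquad∎$$

### 2.2 Description of Algorithm 4, `Est-Phi`

A *closed tree-like walk* of length $2j$ in $H$ is a sequence $w=(\pi_0,\dots,\pi_{2j})$ of nonempty simple paths of $H$, each written as a sequence of nodes. We require that $\pi_0=\pi_{2j}$ consists of a single node, called the *root*. Each other path arises from its predecessor by appending one node or deleting the last node.

Let $\mathcal W_j(H)$ be the set of these walks, and let $V(w)$ be the set of nodes that occur in $w$. Three facts follow from the definition.

- The set $V(w)$ has at most $j+1$ nodes, all within distance $j$ of the root.
- If $H$ has maximum degree at most $D$, each step has at most $D$ choices. Hence at most $D^{2j}$ walks of length $2j$ have a given root.
- The walks in $\mathcal W_j(H[S])$ are exactly the walks $w\in\mathcal W_j(H)$ with $V(w)\subseteq S$.

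Let $H$ have maximum degree at most $D$. By the theorems of Heilmann–Lieb and Godsil (Lemma A.2), there are numbers $\theta_i\in(0,4D]$ such that $\sum_M\lambda^{|M|}=\prod_i(1+\lambda\theta_i)$, where $M$ ranges over the matchings of $H$. Their power sums count tree-like walks. Taking the logarithmic derivative at $\lambda=q$ gives the first identity below, and the second is part of Lemma A.2:
$$\Phi(H)=\sum_i\frac{q\theta_i}{1+q\theta_i},\qquad\qquad\sum_i\theta_i^{\,j}=\frac12|\mathcal W_j(H)|\quad(j\ge1).\tag{5}$$
It thus suffices to approximate $q\theta/(1+q\theta)$ by a polynomial of low degree.

**Lemma 2.9.** There is a polynomial $P(\theta)=\sum_{j=1}^kc_j\theta^j$ with $|c_j|\le4^{k+1}$ such that, for all $\theta\in[0,4D]$,
$$\Big|P(\theta)-\frac{q\theta}{1+q\theta}\Big|\le\frac1q\cdot\frac{q\theta}{1+q\theta}.$$

*Proof.* Let $T_k$ be the Chebyshev polynomial of degree $k$ (Lemma A.3), and set
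$$g(\theta)=\frac{T_k\big(1-\frac{\theta}{2D}\big)}{T_k\big(1+\frac1{2qD}\big)},\qquad P(\theta)=\frac{q\theta\,(1-g(\theta))}{1+q\theta}.$$
Since $g(-1/q)=1$, the function $P$ is a polynomial of degree at most $k$. Also $P(0)=0$.

Let $\xi=1/\sqrt{qD}$. The choice of $D$ gives $\xi k\ge\log(2q)$. Using $1+\xi\ge2^\xi$ for $\xi\in[0,1]$, the denominator of $g$ satisfies
$$T_k(1+\xi^2/2)\ge\tfrac12(1+\xi)^k\ge\tfrac12\,2^{\xi k}\ge q.$$
For $\theta\in[0,4D]$, the numerator of $g$ has absolute value at most 1. So $|g(\theta)|\le1/q$, which gives the approximation bound.

For complex $\theta$ with $|\theta|=1$, we have $|q\theta/(1+q\theta)|\le2$ and $|g(\theta)|\le4^k$. Hence $|P(\theta)|\le4^{k+1}$ on the unit circle. By Cauchy's estimate, the same bound holds for every coefficient. ∎

> **Algorithm 4: `Est-Phi`$(H[S])$**
>
> Enumerate the closed tree-like walks of $H[S]$ of length at most $2k$, and return
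> $$\tilde\Phi=\frac12\sum_{j=1}^kc_j\sum_{w\in\mathcal W_j(H[S])}\rho^{-|V(w)|}.$$

A depth-first enumeration keeps only one walk at a time. The coefficients $c_j$ are rationals of $\operatorname{polylog}(n)$ bits, computable from the Chebyshev recurrence. So $\operatorname{polylog}(n)$ bits of working space suffice.

**Proof of Lemma 2.7.** A walk $w$ of $H$ survives in $H[S]$ with probability $\rho^{|V(w)|}$. By (5),
$$\mathbf E[\tilde\Phi]=\frac12\sum_{j=1}^kc_j|\mathcal W_j(H)|=\sum_iP(\theta_i).$$
Lemma 2.9 and (5) then give $|\mathbf E[\tilde\Phi]-\Phi(H)|\le\Phi(H)/q$.

To bound the variance, write $\tilde\Phi=\sum_v\tilde\Phi_v$, where $\tilde\Phi_v$ collects the walks with root $v$. Using $D\le\Lambda^2$, $\rho=\Lambda^{-4}$ and $k4^{k+1}\le32^k\le\Lambda^k$, we get
$$|\tilde\Phi_v|\le k\,4^{k+1}D^{2k}\rho^{-(k+1)}\le\Lambda^k\cdot\Lambda^{4k}\cdot\Lambda^{8k}=\Lambda^{13k}.$$
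The variable $\tilde\Phi_v$ depends only on which nodes within distance $k$ of $v$ in $H$ belong to $S$. It is therefore independent of $\tilde\Phi_u$ unless $u$ is within distance $2k$ of $v$. There are at most $2D^{2k}\le2\Lambda^{4k}$ such nodes $u$. By the choice of $k$,
$$\mathbf{Var}[\tilde\Phi]\le n\cdot2\Lambda^{4k}\cdot\Lambda^{26k}=2n\Lambda^{30k}\le2n^{3/2}.$$
Chebyshev's inequality gives $\Pr\big[|\tilde\Phi-\mathbf E[\tilde\Phi]|>n^{0.8}\big]\le2n^{-0.1}$. ∎

### 2.3 Larger Approximation Factors

For larger factors we shrink the graph before calling `RefMatch`. We subsample nodes, as in [4], and hash the survivors into buckets, as in [8]. Hashing creates repeated edges, which Theorem 2.8 allows.

**Theorem 2.10.** For $3\le\alpha\le n^{1/5}$, an $\alpha$-estimate can be computed with probability at least $0.99$ in one pass and $O\big(n(\log\log n)^3/(\alpha^2\log n)\big)$ bits.

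*Proof.* If $\alpha\le10^4$, use Theorem 2.8 with $\epsilon=1$. Otherwise let $\eta$ be the power of two in $[4800/\alpha,\,9600/\alpha)$, and let $K$ be the least power of two that is at least $400\eta^2n$.

Choose $V'\subseteq V$ with rate $\eta$ using a 4-wise independent hash function. Independently, choose a pairwise independent function $h:V\to[K]$. For each arriving edge $uv$ with $u,v\in V'$ and $h(u)\ne h(v)$, pass the edge $h(u)h(v)$ to `RefMatch` with $\epsilon=1$. Let $G'$ be the resulting graph on $[K]$, and let $Y'$ be the output.

In parallel, run greedy on $G$ until its matching has more than $400/\eta^2$ edges. If this never happens, return twice the size of that matching, which is a 2-estimate. Otherwise $\eta^2\mu>400$, and we return $8Y'/\eta^2$. We analyze this second case.

Fix a maximum matching of $G$. The number of its edges inside $V'$ has mean $\eta^2\mu$ and variance at most $\eta^2\mu$. With probability at least $0.99$, there are at least $s=\lceil\eta^2\mu/2\rceil$ of them. Note that $s\le\eta^2n/2$.

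Select $s$ such edges independently of $h$. Call one *spoiled* if one of its endpoints shares a bucket with another of the $2s$ endpoints. Each edge is spoiled with probability at most $4s/K\le1/200$. So with probability at least $0.99$, at most half are spoiled, and then $\mu(G')\ge\eta^2\mu/4$.

In the other direction, let $C$ be a vertex cover of $G$ with $|C|\le2\mu$. Then $h(C\cap V')$ covers $G'$. By Markov's inequality, $\mu(G')\le200\eta\mu$ with probability at least $0.99$.

Finally, $\mu(G')\le Y'\le3\mu(G')$ with probability at least $0.99$. Altogether, with probability at least $0.96$,
$$\tau\le2\mu\le8Y'/\eta^2\le4800\mu/\eta\le\alpha\mu.$$
The median of three independent runs succeeds with probability at least $0.99$.

We have $K=\Theta(n/\alpha^2)$ and $\log K=\Theta(\log n)$, so `RefMatch` uses the stated space. Greedy and the hash functions add $O(\alpha^2\log n)$ bits, which is of lower order for $\alpha\le n^{1/5}$. ∎

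## 3 Lower Bound

We now show that the factor in Theorem 2.8 cannot be improved for vertex cover.

**Theorem 3.1 (the factor 2 is necessary).** For every constant $\epsilon\in(0,1)$, a one-pass algorithm that computes a $(2-\epsilon)$-approximation of $\tau$ with probability at least $0.9$ needs $\Omega(n)$ bits.

The hard distribution and its communication bound are taken from the work of Kapralov and Krachun on Max-Cut [19]. We only need to check the gap in vertex cover size.

**Definition 3.2 (DIHP).** In the problem $\mathrm{DIHP}(n,\gamma,r)$, each of $r$ players receives an independent uniformly random matching of size $\gamma n$ on $[n]$, with a private label in $\{0,1\}$ on each edge. There are two equally likely cases.

- In the YES case, each edge $uv$ has label $z_u\oplus z_v$, for a hidden uniform $z\in\{0,1\}^n$.
- In the NO case, all labels are independent and uniform.

The players post one message each, in order. Each player sees the earlier matchings and messages, and the last must identify the case.

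**Lemma 3.3 ([19]).** Let $\delta\in(0,1)$ be a constant, $\gamma=10^{-11}$ and $r=512/(\gamma\delta^2)$. In any protocol that solves $\mathrm{DIHP}(n,\gamma,r)$ with probability at least $2/3$, the longest message has $\Omega(n)$ bits.

**Proof of Theorem 3.1.** Let $\delta=1/\lceil2/\epsilon\rceil$. By leaving a constant number of nodes isolated, we may assume that $\gamma n$ is an integer. Each player feeds its edges with label 1 to the streaming algorithm and posts the memory state.

In the YES case the graph is bipartite, so $\tau\le n/2$. A correct output is then at most $(1-\epsilon/2)n$.

In the NO case, fix a set $I$ of $\lceil\delta n\rceil$ nodes and consider one player. The nodes covered by its matching form a uniform set of size $2\gamma n$. They include at least half of $I$ with probability at most $2^{|I|}(2\gamma)^{|I|/2}\le e^{-\delta n}$.

Reveal this player's edges and labels one at a time. While less than half of $I$ is covered, the next edge lies inside $I$ and has label 1 with probability at least
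$$\frac12\cdot\frac{(|I|/2)(|I|/2-1)}{n^2}\ge\frac{\delta^2}{10}$$
for large $n$. So the player inserts no edge inside $I$ with probability at most
$$e^{-\delta n}+(1-\delta^2/10)^{\gamma n}\le2e^{-\gamma\delta^2n/10}.$$
The players' inputs are independent, so $I$ is an independent set with probability at most $2^re^{-51n}$. A union bound over at most $2^n$ sets shows that, with probability $1-o(1)$,
$$\tau>(1-\delta)n\ge(1-\epsilon/2)n.$$

Comparing the output with $(1-\epsilon/2)n$ therefore solves DIHP with probability at least $0.9-o(1)$. By averaging, we can fix the algorithm's random bits and keep this success probability. Lemma 3.3 now gives the space bound. ∎

## A Math Tools

**Lemma A.1 (Edmonds [11]).** Let $z$ be a nonnegative weighting of the edges of $G$. Suppose that the weight at every node is at most 1, and that the weight inside every set of $2s+1$ nodes is at most $s$. Then $z$ is a convex combination of matchings. In particular, $\sum_ez_e\le\mu(G)$.

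**Lemma A.2 (Heilmann–Lieb [16]; Godsil [15]).** Let $H$ be a simple graph with maximum degree at most $D$, where $D\ge2$. There are real numbers $\theta_1,\dots,\theta_{\mu(H)}\in(0,4(D-1)]$ such that
$$\sum_{M\text{ a matching of }H}\lambda^{|M|}=\prod_{i=1}^{\mu(H)}(1+\lambda\theta_i),\qquad\text{and}\qquad2\sum_{i=1}^{\mu(H)}\theta_i^{\,j}=|\mathcal W_j(H)|\quad\text{for all }j\ge1.$$

In the usual formulation, the numbers $\pm\sqrt{\theta_i}$ are the nonzero roots of the matching polynomial $\sum_M(-1)^{|M|}x^{|V(H)|-2|M|}$. The walks of $\mathcal W_j(H)$ with root $v$ are the closed walks of length $2j$ from the root of the path tree of $H$ at $v$.

**Lemma A.3 (Chebyshev polynomials).** Let $T_0=1$, $T_1(z)=z$ and $T_{j+1}(z)=2zT_j(z)-T_{j-1}(z)$. Then:

1. $|T_k(z)|\le1$ for $z\in[-1,1]$;
2. $T_k(z)\ge\frac12\big(z+\sqrt{z^2-1}\big)^k$ for real $z\ge1$;
3. $|T_k(z)|\le4^k$ for complex $z$ with $|z|\le3/2$.

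The first two items are standard. The third follows from the recurrence by induction.
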